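\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Def}{Def}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The scaling limit of a random walk among a Poisson system of moving traps on $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random walk on $\Z$ is conditioned, under the annealed law, to survive a Poisson system of moving traps until time $t$. We prove that its path, seen from a typical time, has a scaling limit on the spatial scale $t^{1/3}$. The limit is a stationary process which depends only on the diffusivities of the walk and the traps. Contrary to a conjecture of Athreya, Drewitz and Sun, it is not the limit found for immobile traps. We also obtain the second term in the asymptotics of the survival probability, and we show that the endpoint of the walk is only of order $t^{1/4}$, up to logarithms.
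\end{abstract}

\section{Introduction}

For a particle diffusing among immobile Poisson traps, both the survival probability and the surviving paths are well understood \cite{DV75,Sz98}. In one dimension a surviving path stays in a trap-free interval with length of order $t^{1/3}$. After rescaling it converges to a mixture of Brownian taboo processes, that is, Brownian motions conditioned never to leave an interval \cite{S90,S03}. When the traps also diffuse, the model is the trapping reaction $A+B\to B$ of statistical physics, and no scaling limit has been known in one dimension. The purpose of this paper is to find it.

We work in the setting of \cite{ADS17}. The particle $X$ is a continuous time random walk on $\Z$ started at $0$, with jump rate $\kappa>0$ and a non-degenerate jump kernel $p_X$ of mean zero. At time $0$ the sites carry independent Poisson numbers of traps with mean $\nu>0$. The traps move as independent copies of a walk $Y$ with jump rate $\rho>0$ and a symmetric irreducible kernel $p_Y$. Both kernels have a finite exponential moment, and we put
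\[
a^2:=\kappa\sum_x x^2p_X(x),\qquad b^2:=\rho\sum_x x^2p_Y(x).
\]
Let $\xi(s,x)$ count the traps at $x$ at time $s$, and fix a killing rate $\gamma\in(0,\infty]$. The annealed survival probability and path measure are
\[
Z_{t,X}:=\E^\xi\Big[e^{-\gamma\int_0^t\xi(s,X_s)\dd s}\Big],\qquad Z_t:=\E^X[Z_{t,X}],\qquad
P_t(X\in\cdot):=\frac{\E^X[Z_{t,X};\,X\in\cdot]}{Z_t}.
\]
The following is known.

\begin{theorem}[\cite{DGRS12,ADS17}]
For simple random walks, $\ln Z_t\sim-\nu b\sqrt{8t/\pi}$. In the general case there is $\alpha>0$ such that, for every $\epsilon>0$, we have $\alpha t^{1/3}<\sup_{s\le t}|X_s|<t^{11/24+\epsilon}$ with $P_t$-probability tending to one.
\end{theorem}

For Brownian motion among Brownian traps, \"Oz \cite{O19} lowered the exponent $11/24$ to $5/11$. In dimensions $d\ge6$ there is an invariance principle \cite{ADS24}. For $d=1$ it was conjectured in \cite[Remark 2]{ADS17} that the right scale is $t^{1/3}$, and that the rescaled path has the same limit as for immobile traps.

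\subsection{Main Results}

We first describe the finite volume approximations of the limit. Let $\mathbf P$ be the law of Brownian motion from $0$ with variance $a^2$ per unit time. Let $(R_r)_{r\in\R}$ be $b$ times a two-sided three-dimensional Bessel process with $R_0=0$. For functions $x,D$ on an interval $J$, set
\[
g_J(x,D):=\max_J(x-D)+\max_J(-x-D).
\]
For $M\ge1$ and $x\in C[0,M]$, define
\begin{equation}\label{piM}
U_M(x):=\int_0^M\E^R\big[g_{[0,M]}(x,R_{\cdot-s})\big]\dd s,\qquad z_M:=\mathbf E[e^{-U_M}],\qquad \pi_M:=z_M^{-1}e^{-U_M}\,\mathbf P .
\end{equation}
Paths are extended by constants outside their time interval. Let $\zeta^M:=x_{S+\cdot}-x_S$, where $x$ has law $\pi_M$ and $S$ is independent and uniform on $[0,M]$.

\subsubsection{Scaling limit of $X$}

The spatial scale of the path varies with time. For $0<s<t$ put
\[
\ell(s):=\Big(\frac{\pi}{\nu}\sqrt{s(t-s)}\Big)^{1/3},\qquad X^{(s)}_r:=\frac{X_{s+r\ell(s)^2}}{\ell(s)},\quad r\in\R.
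\]
Note that $X^{(s)}$ is not recentred.

\begin{theorem}\label{thm:main}
There is a continuous stationary process $(\Xi_r)_{r\in\R}$, whose law depends only on $a$ and $b$, such that for all $0\le u<v\le1$,
\[
\frac1{(v-u)t}\int_{ut}^{vt}\delta_{X^{(s)}}\dd s\ \longrightarrow\ {\rm Law}(\Xi)\qquad\text{as }t\to\infty,
\]
weakly on the Skorokhod space over $\R$, in $P_t$-probability. The process $\Xi-\Xi_0$ is the limit in law of $\zeta^M$ as $M\to\infty$. The law of $\Xi$ is symmetric, and that of $\Xi_0$ has unbounded support.
\end{theorem}

In particular, if $\Theta$ is independent of $X$ and uniform on $(0,1)$, then under $P_t$,
\[
t^{-1/3}X_{\Theta t}\ \Longrightarrow\ (\pi/\nu)^{1/3}\big(\Theta(1-\Theta)\big)^{1/6}\,\Xi_0 ,
\]
with $\Theta$ and $\Xi$ independent on the right.

\begin{remark}
The limit differs from that for immobile traps in three ways. It is not confined to an interval, its centre is not random, and its scale varies along $[0,t]$. The reason is as follows. Immobile traps charge the path for its whole range. A moving trap mainly feels the path near the times of its own extrema, which follow the arcsine law. The cost is therefore an integral of local oscillations against the arcsine density $\nu^{-1}\ell(s)^{-3}$.
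\end{remark}

\subsubsection{Second order asymptotics of the survival probability}

Let ${\rm B}$ denote the Beta function.

\begin{theorem}\label{thm:Z}
The limit $\mathfrak f=\mathfrak f(a,b):=-\lim_{M\to\infty}M^{-1}\ln z_M$ exists in $(0,\infty)$, and
\[
\ln Z_t=-\nu b\sqrt{\frac{8t}\pi}-\mathfrak f\,{\rm B}\big(\tfrac23,\tfrac23\big)\Big(\frac\nu\pi\Big)^{2/3}t^{1/3}+O\big(t^{\frac13-\frac1{400}}\big).
\]
\end{theorem}

\begin{remark}
Like the first term, the second does not depend on $\gamma$. A correction of order $t^{1/3}$ was predicted by Anton and Bray \cite{AB04}, from a lower bound for $a\ll b$ and from simulations. Its calculation is listed as an open problem in \cite[Section 4.3]{BMS13}.
\end{remark}

\subsubsection{The endpoint of $X$}

\begin{theorem}\label{thm:end}
There is $C<\infty$ such that, with $P_t$-probability tending to one,
\[
|X_s|\le(\ln t)^C\Big(t^{1/4}+\big(s(t-s)\big)^{1/6}\Big)\ \text{ for all }s\in[0,t],\qquad |X_t|\ge(\ln t)^{-C}t^{1/4}.
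\]
\end{theorem}

\begin{remark}
Thus $|X_t|=t^{1/4+o(1)}$: the walk spends most of its time at distance of order $t^{1/3}$ and then comes back. The exponent $1/4$ was predicted in \cite{BMB03,ABB05} by perturbative arguments. The theorem also shows that $(t^{-1/3}X_{rt^{2/3}})_{r\ge0}$, which converges to the taboo mixture for immobile traps, converges here to zero.
\end{remark}

\begin{remark}
We do not prove convergence of $X^{(s)}$ at a single deterministic time $s=ut$. We also do not determine the logarithmic factors in Theorem \ref{thm:end}, and we have no closed formula for $\mathfrak f$.
\end{remark}

The proofs start from the observation that the Brownian version of the model is a log-concave perturbation of Wiener measure. We analyse it with the Gaussian correlation and Pr\'ekopa--Leindler inequalities. We then show that the lattice model differs from it by only a power of $\ln t$ in the exponent. The idea of looking near the maximum of a trap comes from \cite{ADS17}, as do the estimates on holes and thin points that we need. The Gaussian correlation inequality was used to confine path measures with pair interactions in \cite{BP22,Se24,BSS23}. The passage from Pr\'ekopa--Leindler to deviation bounds follows Maurey \cite{M91}.

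Throughout, $t$ is large, and $c,C$ are positive constants that may depend on the model and may change between occurrences. We write $f\asymp g$ for $cg\le f\le Cg$. The symbol $\Lambda$ stands for $(\ln t)^C$, with the same convention on $C$. We fix $\eta:=(\ln t)^{-2}$.

\medskip
{\bf Layout:} Section \ref{s:B} introduces the Brownian model, and Section \ref{s:comp} compares it with the lattice model. Theorems \ref{thm:end}, \ref{thm:Z} and \ref{thm:main} are proved in Sections \ref{s:end}, \ref{s:Z} and \ref{s:main}, respectively.

\section{The Brownian model}\label{s:B}

\subsection{Rewriting in terms of the range}

Attach to $Y$ an independent Poisson process of \emph{marks} in time, with rate $\gamma$. If $\gamma=\infty$, every time is a mark. The expectation $\E^Y$ includes the marks. For a path $f$ write $\osc_Jf:=\sup_Jf-\inf_Jf$. If $f$ is integer valued, let $\Def_J(f)$ be the number of integers in $[\inf_Jf,\sup_Jf]$ that $f$ does not visit at any mark in $J$. We omit $J$ when $J=[0,t]$. By \cite[Section 4.2]{ADS17},
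\[
Z_{t,X}=e^{-\nu b\sqrt{8t/\pi}-\cH(X)},\qquad \cH(X):=\nu\,\E^Y\big[\osc(Y+X)+1-\Def(Y+X)\big]-\nu b\sqrt{8t/\pi}.
\]
Let $B$ be a Brownian motion with variance $b^2$ per unit time, and let $D:=\max_{[0,t]}B-B$. By the symmetry of $B$, the Brownian analogue of $\cH$ is
\begin{equation}\label{H}
H(x):=\nu\,\E[\osc(B+x)]-\nu b\sqrt{8t/\pi}=\nu\,\E[g_{[0,t]}(x,D)].
\end{equation}
The function $g_{[0,t]}(\cdot,D)$ is convex, even, non-negative and invariant under adding constants. Hence so is $H$. Put
\[
\cZ:=\mathbf E[e^{-H}],\qquad \mu:=\cZ^{-1}e^{-H}\,\mathbf P .
\]
This is the annealed path measure for Brownian motion among hard Brownian traps.

\subsection{Scales}

We use two measures on $[0,t]$: the arcsine law $m(\dd s):=\nu^{-1}\ell(s)^{-3}\dd s$, and the clock $\tau(\dd s):=\ell(s)^{-2}\dd s$. The total mass of $\tau$ is
\[
T:=\tau([0,t])={\rm B}(\tfrac23,\tfrac23)(\nu/\pi)^{2/3}t^{1/3}.
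\]
For an interval $I=[s_-,s_+]\subset[0,t]$ let $\ell_I:=\max_I\ell$. Direct integration gives
\begin{equation}\label{sc1}
\tau(I)\asymp\frac{|I|}{\ell_I^2},\qquad m(I)\asymp\frac{|I|}{\ell_I^3}\asymp\Big(1\wedge\sqrt{\frac{|I|}{s_-}}\Big)\Big(1\wedge\sqrt{\frac{|I|}{t-s_+}}\Big).
\end{equation}
If $I\subset J$, then $(\ell_J/\ell_I)^6\le C|J|/|I|$. Therefore
\begin{equation}\label{sc2}
ct^{1/4}\le\ell_J\,\tau(J)^{-1/4}\le C\ell_I\,\tau(I)^{-1/4},
\end{equation}
where the first inequality is the second one applied to $J\subset[0,t]$. Since $m\le1$, we also have $|I|^{1/3}\le C\ell_I$ and $\tau(I)\le C|I|^{1/3}$.

\subsection{Tools}

\emph{Gaussian correlation inequality} (GCI, \cite{R14}). If $f,g$ are even, log-concave, upper semicontinuous and $[0,1]$-valued, then $\mathbf E[fg]\ge\mathbf E[f]\,\mathbf E[g]$. In particular, $\mu$ and $\pi_M$ give at least as much mass as $\mathbf P$ to every closed symmetric convex set. We combine this with the small ball bound $\mathbf P(\osc_Jx\le w)\ge ce^{-C|J|/w^2}$.

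\smallskip
\emph{Pr\'ekopa--Leindler inequality} (see \cite{FU00} for Wiener space). Let $\|k\|^2:=\int(k')^2$. Suppose that $f_0,f_1,f_2\ge0$ satisfy $f_0(z)^2\ge f_1(z+k)f_2(z-k)e^{-\|k\|^2/a^2}$ for all $z$ and all Cameron--Martin $k$. Then $(\mathbf Ef_0)^2\ge\mathbf Ef_1\,\mathbf Ef_2$. Define
\[
\Gamma(x,y):=H(x)+H(y)-2H\big(\tfrac{x+y}2\big)+a^{-2}\big\|\tfrac{x-y}2\big\|^2 .
\]
For Borel sets $A,A'$ the inequality gives
\begin{equation}\label{PL}
\mu(A)\,\mu(A')\le\exp\Big\{-\inf_{x\in A,\,y\in A'}\Gamma(x,y)\Big\}.
\end{equation}
The same holds with any other convex function in place of $H$.

\smallskip
\emph{Meanders.} The time $\sigma$ of the maximum of $B$ has law $m$. Given $\sigma=s$, the two halves of $D$ are independent Brownian meanders of lengths $s$ and $t-s$ \cite{D83}. A meander of length $h$ is the Doob transform of $B$ by $\psi_{h-r}(y):=\P(\min_{[0,h-r]}B>-y)$, which is increasing and concave in $y$. This gives three facts.
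\begin{itemize}
\item[(M1)] Its drift is at most $b^2/y$, so it can be coupled below $R$.
\item[(M2)] Its law on $[0,d]$ has density at most $(1-d/h)^{-1/2}$ with respect to that of $R$.
\item[(M3)] Its minimum over $[d,h]$ is at most $w$ with probability at most $Cw/\sqrt d$. Indeed, from height $y$ it reaches $w$ with probability at most $w/y$, and its value at time $d$ stochastically dominates the endpoint of a meander of length $d$.
\end{itemize}

\emph{Barriers.} For fixed $A$, all $L\ge1$ and all $h\le t$,
\begin{equation}\label{bar}
\P\big(B_r\le\sqrt L\pm A\eta\sqrt{L+r}\ \ \forall r\le h\big)\asymp1\wedge\sqrt{L/h}.
\end{equation}
For a flat barrier this is the reflection principle. The curved part of the barrier has squared Cameron--Martin norm at most $C\eta^2\ln t$. By H\"older's inequality with exponent $\ln t$, removing it changes these probabilities by a bounded factor.

\smallskip
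\emph{Random walk estimates.} Let $S$ be a mean zero walk with an exponential moment, and let $h\le t$.
\begin{itemize}
\item[(R1)] There is a coupling with a Brownian motion $S'$ of the same variance such that $\P(\sup_{[0,h]}|S-S'|>C\ln t+y)\le Ce^{-cy}$ for $y>0$ \cite{KMT76}.
\item[(R2)] If $S$ is irreducible, then $\E\exp\{c\,\E[\Def_{[0,h]}(S)\mid S]/\ln t\}\le C$ \cite[Theorem 1.4 and Proposition 2.1]{ADS17}.
\item[(R3)] The Pascal principle \cite[Proposition 2.1]{DGRS12} states that $\cH(X)\ge\cH(0)$. By (R1) and (R2), $\cH(0)\ge-C\ln t$.
\end{itemize}

\subsection{A priori bounds}

\begin{lemma}\label{l:dens}
We have $\cZ\ge e^{-CT}$. For every interval $J$ with $|J|\ge1$, the $\mu$-law of the increments on $J$ has density at most $\exp\{C|J|^{1/3}\}$ with respect to their $\mathbf P$-law.
\end{lemma}

\begin{proof}
Write $x=y+z$, where $y$ carries the increments on $J$ and $z$ carries the others. The density is $\varphi(y)/\cZ$, where $\varphi(y):=\mathbf E^z[e^{-H(y+z)}]$. The function $\varphi$ is even, and Pr\'ekopa--Leindler gives $\varphi(0)^2\ge\varphi(y)\varphi(-y)$. Hence $\varphi\le\varphi(0)$. Since $H(y+z)\le H(z)+\nu\osc y$, restricting to $\osc y\le|J|^{1/3}$ gives $\cZ\ge\varphi(0)\exp\{-C|J|^{1/3}\}$. For $J=[0,t]$ we have $\varphi(0)=1$.
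\end{proof}

For $N\ge1$ consider the closed symmetric convex set
\[
\cC_N:=\big\{x:\ \osc_Ix\le\eta\sqrt{|I|}\ \text{ for every interval $I$ with }\tau(I)\ge N\big\}.
\]

\begin{lemma}\label{l:conf}
There is $C_1\ge1$ such that $N(\lambda):=(\ln t)^{C_1}\lambda^{2/3}$ satisfies $\mu(\cC_{N(\lambda)}^c)\le e^{-\lambda}$ for all $\lambda\ge1$.
\end{lemma}

\begin{proof}
Fix $I$ with $\tau(I)\ge1$, and let $\delta:=(\ln t)^{-8}$. Define
\[
\mathcal A:=\big\{D_r\ge\delta\sqrt{|r-\sigma|}\text{ whenever }|r-\sigma|\ge|I|\big\},\qquad H_I(x):=\nu\,\E\big[g_{[0,t]}(x,D);\,\sigma\in I,\,\mathcal A\big].
\]
Both $H_I$ and $H-H_I$ are even, convex and non-negative. By GCI,
\begin{equation}\label{dec}
\mu[e^{H_I}]=\frac{\mathbf E[e^{-(H-H_I)}]}{\mathbf E[e^{-H}]}\le\frac1{\mathbf E[e^{-H_I}]}.
\end{equation}
Let $s_0$ be the midpoint of $I$. Consider the event that $x$ oscillates by at most $\ell_I$ within distance $2|I|$ of $s_0$, and by at most $\frac\delta2\sqrt h$ within distance $2h$ of $s_0$ for each $h=2^i|I|$, $i\ge1$. By GCI and the small ball bound, its $\mathbf P$-probability is at least $e^{-C\tau(I)-\Lambda}$. On this event and on $\{\sigma\in I\}\cap\mathcal A$, we have $|x_r-x_{s_0}|\le D_r$ whenever $|r-s_0|>2|I|$. Hence $g_{[0,t]}(x,D)\le2\ell_I$, and so $H_I(x)\le2\nu m(I)\ell_I\le C\tau(I)$. Now \eqref{dec} gives $\mu[e^{H_I}]\le e^{C\tau(I)+\Lambda}$.

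Suppose next that $\osc_Ix\ge\frac\eta2\sqrt{|I|}$. For each $s\in I$ there is $r\in I$ with $|x_r-x_s|\ge\frac\eta4\sqrt{|I|}$. Given $\sigma=s$, we have $g_{[0,t]}(x,D)\ge|x_r-x_s|-D_r$. By (M1), the event $D_r\le\frac\eta8\sqrt{|I|}$ has conditional probability at least $c\eta^3$. By (M3) on dyadic scales, $\mathcal A^c$ has conditional probability at most $C\delta\ln t=o(\eta^3)$. Therefore
\[
H_I(x)\ge c\eta^4m(I)\sqrt{|I|}\ge c\eta^4\tau(I)^{3/2}.
\]
It follows that $\mu(\osc_Ix\ge\frac\eta2\sqrt{|I|})\le\exp\{-c\eta^4\tau(I)^{3/2}+C\tau(I)+\Lambda\}$. A union bound over the intervals with endpoints in $\Z\cup\{t\}$ finishes the proof.
\end{proof}

\section{Comparison with the Brownian model}\label{s:comp}

\begin{proposition}\label{p:comp}
There is a measurable space carrying paths $X,W$ and probability measures $\widehat P,\widehat\mu$, such that $X$ has law $P_t$ under $\widehat P$, $W$ has law $\mu$ under $\widehat\mu$, and the following hold for some power $\lambda_0\ge(\ln t)^2$ of $\ln t$.
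\begin{itemize}
\item[\rm(i)] $|\ln Z_t+\nu b\sqrt{8t/\pi}-\ln\cZ|\le\lambda_0$.
\item[\rm(ii)] $\widehat P(E)\le e^{\lambda_0}\widehat\mu(E)+1/t$ for every event $E$.
\item[\rm(iii)] With $\widehat P$-probability at least $1-2/t$, we have $\sup|X-W|\le\Lambda t^{2/9}$, and $\osc_IX\le2\eta\sqrt{|I|}$ for all $I$ with $\tau(I)\ge\Lambda$.
\end{itemize}
\end{proposition}

The measure $\mu$ lives on an event of $\mathbf P$-probability about $e^{-cT}$. On such an event, a coupling error in (R1) can be as large as $T$, which is the order of $H$ itself. We will therefore couple locally, and show that a local error affects $H$ only with a small weight. The weights come from the following lemma.

\begin{lemma}\label{l:avoid}
Let $d\ge t^{1/4}$, and let $f:[0,\infty)\to\Z$ be measurable with $|f(r)|\le3\eta\sqrt{d+r}$. Let $\varrho$ be the first mark $r$ with $Y_r=f(r)$. Then for $z\in\Z$ and $h\le t$,
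\[
\P^Y_z(\varrho>h)\le C(|z|+\sqrt d)/\sqrt h .
\]
\end{lemma}

\begin{proof}
We may assume $\gamma<\infty$. Let $q(h):=\P_z(\varrho>h)$, and let $u(h)$ be the expected time spent at $0$ before $h\wedge\varrho$.

Fix $h\ge d$ and put $w:=6\eta\sqrt h$, so that $|f|\le w$ on $[0,3h]$. Consider a time window of length $2w^2$ which starts at a visit to $0$ during $[h,2h]$. By the local limit theorem, the number of marks in its second half at which $Y=f$ has mean at least $cw$ and second moment at most $Cw^2$. So the window contains such a mark with probability at least $c$. The expected time spent at $0$ in the window is at most $Cw$. Covering the visits to $0$ in $[h,2h]$ by successive windows, we get
\[
u(2h)\le u(h)+C\eta\sqrt h\,q(h).
\]

Let $\mathfrak a(y)\asymp|y|$ be the potential kernel of $Y$, normalised so that $\mathfrak a(Y)$ minus the time spent at $0$ is a martingale. Then $\E_z[\mathfrak a(Y_{2h});\varrho>2h]\le C|z|+u(2h)$. Splitting according to whether $|Y_{2h}|\ge\epsilon\sqrt h$, we obtain
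\[
q(2h)\le\frac{C(|z|+u(2h))}{\epsilon\sqrt h}+C\epsilon\,q(h).
\]
Fix $\epsilon$ small, and let $v$ be the maximum of $\sqrt h\,q(h)$ over $h=2^id\le t$, $i\ge0$. Since $u(d)\le C\sqrt d$, the two displays give $v\le C(|z|+\sqrt d)+(C\eta\ln t+\frac12)v$. As $\eta\ln t\to0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:comp}]
\emph{Step 1: the coupling.} Divide $[0,t]$ into $\lceil T\rceil$ \emph{cells} $I_j$ of equal $\tau$-measure, and write $\ell_j:=\ell_{I_j}$. Then $|I_j|\asymp\ell_j^2\ge c\sqrt t$, and $\sum_j1/\ell_j\asymp\sum_jm(I_j)=1$.

Under a measure $Q_0$, let $(X^j,W^j)$ be independent pairs on $[0,|I_j|]$, each consisting of a copy of $X$ and a Brownian motion coupled as in (R1). We realise $X^j$ as a function of $W^j$ and an independent uniform variable $\omega_j$. Put
\[
\cE_j:=\sup|X^j-W^j|+\E^Y\big[\Def_{[0,|I_j|]}(Y+X^j)\big],\qquad \cE_0:=0 .
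\]
By (R1), (R2) for the walk $X+Y$, and Jensen's inequality, there is $\theta=c/\ln t$ such that
\begin{equation}\label{mom}
Q_0[e^{4\theta\cE_j}]\le C.
\end{equation}

Let $K:=T(\ln t)^5$, and let $e_j$ be the final value of $X^j-W^j$. If $|e_j|\le K$, let $\bar e_j$ be $e_j$ rounded towards zero to a multiple of $1/t$. Otherwise let $\bar e_j:=0$. Also set $\bar e_0:=0$. Define $X$ by concatenating the $X^j$. Define $W$ by concatenating the paths $r\mapsto W^j_r+\bar e_{j-1}r/|I_j|$. The error made in one cell is thus corrected in the next. If all $\cE_i\le K$, then
\begin{equation}\label{XW}
|X-W|\le\cE_j^*:=1+\cE_{j-1}+\cE_j\qquad\text{on }I_j .
\end{equation}
Let $\Delta_j$ be the final value of $W^j$, and define $Q_1$ by
\begin{equation}\label{gir}
\ln\frac{\dd Q_1}{\dd Q_0}=-\sum_j\frac{\bar e_{j-1}\Delta_j+\bar e_{j-1}^2/2}{a^2|I_j|}.
\end{equation}
Under $Q_1$ the path $W$ has law $\mathbf P$ and is independent of $(\omega_j)$. Let $\widehat P$ and $\widehat\mu$ be the normalisations of $e^{-\cH(X)}Q_0$ and $e^{-H(W)}Q_1$. With $V:=\cH(X)-H(W)+\ln(\dd Q_1/\dd Q_0)$, we have
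\begin{equation}\label{RN}
Z_t=e^{-\nu b\sqrt{8t/\pi}}\,\cZ\,\widehat\mu[e^{-V}],\qquad \frac{\dd\widehat P}{\dd\widehat\mu}=\frac{e^{-V}}{\widehat\mu[e^{-V}]}.
\end{equation}

\emph{Step 2: the errors under $\widehat\mu$.} By Cauchy--Schwarz and \eqref{mom}, the $Q_1$-expectation of $e^{2\theta\cE_j}$, given the earlier cells, is at most $C\exp\{\bar e_{j-1}^2/(2a^2|I_j|)\}$. This exponent is at most $CK^2/\sqrt t\le\Lambda t^{1/6}$. It is also at most $\theta\cE_{j-1}$, because $K/\sqrt t=o(\theta)$.

Let $J$ be a union of consecutive cells, beginning with $I_i$. It contains at most $C|J|^{1/3}$ cells, and $t^{1/6}\le C|J|^{1/3}$. Use the first bound on the exponent for $j=i$ and the second for $j>i$. Iterating over the cells, we get for every value $e$ of $\bar e_{i-1}$,
\[
Q_1\Big[\exp\Big\{\theta\sum_{I_j\subset J}\cE_j\Big\}\,\Big|\,\bar e_{i-1}=e\Big]\le\exp\{\Lambda|J|^{1/3}\}.
\]
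The sum is a function of $e$, of $(\omega_j)$, and of the increments of $W$ on $J$. Under $\widehat\mu$ the $\omega_j$ are still independent of $W$, and there are at most $t^2$ possible values of $e$. Bound the exponential by its sum over all these values and apply Lemma \ref{l:dens}. This yields $\widehat\mu[\exp\{\theta\sum_{I_j\subset J}\cE_j\}]\le\exp\{\Lambda|J|^{1/3}\}$.

Now let $1\le\lambda\le T(\ln t)^3$ and $N:=N(\lambda)$. By Lemma \ref{l:conf} and a union bound over $J$, the event
\[
\mathcal G_\lambda:=\Big\{W\in\cC_N,\quad\sum_{I_j\subset J}\cE_j\le\Lambda|J|^{1/3}+C\lambda\ln t\ \text{ for all such }J\Big\}
\]
satisfies $\widehat\mu(\mathcal G_\lambda^c)\le2e^{-\lambda}$.

\emph{Step 3: a bound on $V$.} We work on $\mathcal G_\lambda$. All $\cE_j$ are at most $K$, so \eqref{XW} holds. Since $\ell_j\ge ct^{1/4}$ and $\lambda^{2/3}\le\Lambda t^{2/9}$, we have
\begin{equation}\label{small}
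\cE_j^*\le\Lambda(\ell_j^{2/3}+\lambda)=o(\eta\ell_j\sqrt N).
\end{equation}
If $\tau(I)\ge N$ and $I$ meets $I_j$, then $\sqrt{|I|}\ge c\ell_j\sqrt N$. Consequently
\begin{equation}\label{oscX}
\osc_IX\le2\eta\sqrt{|I|}\qquad\text{whenever }\tau(I)\ge N.
\end{equation}

Fix a cell $I_j$. Choose $I\supset I_j$ with $\tau(I)=N$, and let $d:=|I|$. By \eqref{sc1} and \eqref{sc2}, $m(I)\le CN/\ell_j$ and $\sqrt d\le CN\ell_j$. Let $x$ be $X$ or $W$. Within time $r$ from either end of $I_j$, the path $x$ moves by at most $2\eta\sqrt{d+r}$.

Condition on the increments and marks of $Y$ in $I_j$, and put $O:=\osc_{I_j}Y$. Let $y$ be a level in the closed convex hull of $(Y+x)(I_j)$. Apply Lemma \ref{l:avoid} forwards and backwards from $I_j$, and use \eqref{sc1}. We find that each of the following events has conditional probability at most $C(1+O^2/d)\,m(I)$.
\begin{itemize}
\item For $x=X$ and integer $y$: the path $Y+X$ is not at $y$ at any mark outside $I_j$.
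\item The path $Y+x$ never exceeds $y$, so that $Y$ avoids $\lfloor y-x\rfloor+1$. The same applies to never going below $y$.
\end{itemize}
Since $\E[O^2]\le Cd$, the supremum or the infimum of $Y+x$ is achieved on $I_j$ with probability at most $Cm(I)$. Hence, by \eqref{XW},
\[
\big|\E^Y\osc(Y+X)-\E^Y\osc(Y+W)\big|\le CN\sum_j\cE_j^*/\ell_j .
\]
Each level counted by $\Def(Y+X)$ is counted by $\Def_{I_j}(Y+X)$ for some $j$, and is not visited at any mark outside that cell. The event $O>\sqrt{|I_j|}\ln t$ has probability at most $Ce^{-c(\ln t)^2}$ and contributes $o(1/t)$. Therefore
\[
\E^Y\Def(Y+X)\le1+\Lambda N\sum_j\cE_j/\ell_j .
\]
By (R1), $|\E^Y\osc(Y+W)-\E\osc(B+W)|\le C\ln t$. Finally $|\Delta_j|+|\bar e_{j-1}|\le C\sqrt d\le CN\ell_j$, so \eqref{gir} is at most $CN\sum_j\cE_j^*/\ell_j$ in absolute value. Altogether,
\[
|V|\le\Lambda N\sum_j\cE_j^*/\ell_j .
\]

Group the cells into $O(\ln t)$ intervals $J$ according to their dyadic distance from $0$ or $t$. In each group $\ell_j\asymp\ell_J\ge c\max(|J|^{1/3},t^{1/4})$. The definition of $\mathcal G_\lambda$ then gives
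\[
|V|\le\Lambda\lambda^{2/3}\big(1+\lambda t^{-1/4}\big).
\]
Recall that $\lambda^{2/3}\le\Lambda t^{2/9}$. It follows that, for a large enough power $\lambda_0$ of $\ln t$,
\begin{equation}\label{tail}
\widehat\mu(|V|>\lambda/4)\le2e^{-\lambda}\qquad\text{for }\lambda_0\le\lambda\le T(\ln t)^3 .
\end{equation}

\emph{Step 4: conclusion.} Let $\mathcal G'$ be the event that $\sum_j\cE_j\le T(\ln t)^{5/2}$ and $|\Delta_j|\le|I_j|$ for all $j$. On $\mathcal G'$, \eqref{XW} and \eqref{gir} give directly
\[
|V|\le C\ln t+C\sum_j\cE_j^*\le\tfrac14T(\ln t)^3 .
\]
By \eqref{mom} and independence, $Q_0(\mathcal G'^c)\le\exp\{-cT(\ln t)^{3/2}\}$. So by (R3) and Lemma \ref{l:dens},
\[
\widehat\mu[e^{-V};\mathcal G'^c]=\cZ^{-1}Q_0[e^{-\cH(X)};\mathcal G'^c]\le e^{-T}.
\]
Summing \eqref{tail} over dyadic $\lambda$, we conclude that $\widehat\mu[e^{-V};|V|>\lambda_0/4]\le Ce^{-\lambda_0/2}$. Also $\widehat\mu(|V|\le\lambda_0/4)\ge\frac12$. Together with \eqref{RN}, this proves (i) and (ii). Applying (ii) to $\mathcal G_{2\lambda_0}^c$ and using \eqref{small} and \eqref{oscX} proves (iii).
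\end{proof}

\section{Proof of Theorem \ref{thm:end}}\label{s:end}

Write $\langle x\rangle_d:=\frac1{2d}\int_{-d}^dx_r\dd r$ and $\mathcal B:=[t^{9/10},t-t^{9/10}]$. Part (b) of the next result will fix the centre of $\Xi$.

\begin{proposition}\label{p:rig}
Let $\lambda\ge\ln t$ be a fixed power of $\ln t$. Each of the following events has $\mu$-probability at least $1-e^{-\lambda}$.
\begin{itemize}
\item[\rm(a)] $|x_s|\le\Lambda(\ell(s)+t^{1/4})$ for all $s\in[0,t]$.
\item[\rm(b)] $|\langle x^{(s)}\rangle_d|\le\Lambda d^{-1/10}$, for any given $s\in\mathcal B$ and $1\le d\le t^{1/100}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $N:=N(4\lambda)$. Take $x,y\in\cC_N$ with $\Gamma:=\Gamma(x,y)\le8\lambda$, and put $z:=(x+y)/2$ and $k:=(x-y)/2$. Both $z$ and $k$ lie in $\cC_N$. We first prove the bounds (a) and (b) for $k$.

Let $S:=B+z$ and $G:=\max(S+k)+\max(S-k)-2\max S\ge0$. The contribution of $B-z$ to $\Gamma$ is non-negative by convexity, so $\Gamma\ge\nu\E[G]$.

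For an interval $I$ with $\tau(I)\ge N$, let $M_I$ be the maximum of $S$ on $I$, attained at $\sigma_I$. Let $E_I$ be the event that $M_I-S$ lies in $[\sqrt{|I|},2\sqrt{|I|}]$ at both ends of $I$. It depends only on the increments on $I$, and $\P(E_I)\ge c$ because $\osc_Iz\le\eta\sqrt{|I|}$. Define
\[
k_I:=\E[k(\sigma_I)\mid E_I],
\]
which is an average of $k$ over $I$.

\emph{Step 1: two nearby intervals.} Call disjoint intervals $I,J$ \emph{linked} if their lengths and the distance between them agree within a factor $10^3$. We claim that for linked intervals with $\tau(I),\tau(J)\ge N$,
\begin{equation}\label{link}
|k_I-k_J|\le C\sqrt\Gamma\,\ell_I\,\tau(I)^{-1/4}.
\end{equation}
Condition on increments on $I$ and $J$ for which $E_I\cap E_J$ holds. Put $\beta:=|k(\sigma_I)-k(\sigma_J)|\le C\eta\sqrt{|I|}$. The difference $M_J-M_I$ equals, up to sign, the increment of $S$ across the gap plus a known quantity of size $O(\sqrt{|I|})$. So $|M_J-M_I|\le\beta/2$ with probability at least $c\beta/\sqrt{|I|}$.

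Given such an increment, the bridge across the gap stays below $M_I\vee M_J$ with probability at least $c$. By \eqref{bar} and \eqref{sc1}, the two outer pieces of $S$ do so with probability at least $c\,m(I)$. When all this happens, $2\max S\le M_I+M_J+\beta/2$. We always have $\max(S+k)+\max(S-k)\ge M_I+M_J+\beta$, and so $G\ge\beta/2$. Hence
\[
\Gamma\ge c\,\frac{m(I)}{\sqrt{|I|}}\,\E[\beta^2\mid E_I\cap E_J]\ge c\,\frac{\tau(I)^{1/2}}{\ell_I^2}\,(k_I-k_J)^2,
\]
which is \eqref{link}.

\emph{Step 2: chaining.} Let $|I|\le t/100$ and $\tau(I)\ge C_2N$, with $C_2$ large. By doubling lengths, we can join $I$ to the fixed interval $I_*:=[t/2,\,t/2+t/100]$ by a chain of $O(\ln t)$ successively linked intervals $J$. We choose them so that $|J|\ge|I|$ and ${\rm dist}(I,J)\le C|J|$. The values of $\ell_J$ and $\tau(J)$ are then comparable to those of the convex hull of $I\cup J$. So $\tau(J)\ge N$, and \eqref{link} and \eqref{sc2} give $|k_I-k_{I_*}|\le\Lambda\ell_I\tau(I)^{-1/4}$.

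Apply this to the interval $I$ that starts at $0$ and has $\tau(I)=C_2N$. There $\ell_I\le\Lambda t^{1/4}$, and $|k_I|\le\sqrt{|I|}\le\Lambda t^{1/4}$ because $k(0)=0$. Thus $|k_{I_*}|\le\Lambda t^{1/4}$. Using \eqref{sc2} again, we get for every $I$ as above
\begin{equation}\label{kI}
|k_I|\le\Lambda\,\ell_I\,\tau(I)^{-1/4}.
\end{equation}

For $s\in[0,t]$ choose $I\ni s$ with $\tau(I)=C_2N$. Then $\osc_Ik\le\Lambda\ell_I$ and $\ell_I\le\Lambda(\ell(s)+t^{1/4})$. This proves (a) for $k$.

For (b) we may assume that $d$ exceeds a large power of $\ln t$, since otherwise (a) suffices. Write $\ell=\ell(s)$. Divide $J:=[s-d\ell^2,s+d\ell^2]$ into intervals $I$ of equal length $L\asymp d^{2/5}\ell^2$. By \eqref{kI}, $|k_I|\le\Lambda\ell d^{-1/10}$ for each of them. Moreover
\[
\frac1{|J|}\sum_I\int_I|k-k_I|\le\frac L{|J|}\int_J|k'|\le\frac{L\|k\|}{\sqrt{|J|}}\le C\sqrt\Gamma\,\ell\,d^{-1/10}.
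\]
This proves (b) for $k$.

\emph{Step 3: from pairs to probabilities.} Let $\varphi$ be a linear functional such that $|\varphi(k)|\le r$ for all pairs $x,y$ as above. Put $A:=\cC_N\cap\{\varphi>r\}$. If $x\in A$ and $y\in-A$, then $\varphi(k)>r$, so $\Gamma(x,y)>8\lambda$. By \eqref{PL} and symmetry, $\mu(A)=\mu(-A)\le e^{-4\lambda}$. Since $\mu(\cC_N^c)\le e^{-4\lambda}$, part (b) follows. Part (a) follows at integer times by a union bound, and at all other times from the definition of $\cC_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:end}]
The upper bound follows from Proposition \ref{p:rig}(a) with $\lambda=2\lambda_0$ and Proposition \ref{p:comp}(ii),(iii), since $2/9<1/4$.

For the lower bound, Proposition \ref{p:comp}(iii) provides $d$ with $\sqrt t\le d\le\Lambda\sqrt t$ such that, for any $L\le d$ and with $P_t$-probability tending to one,
\[
|X_{t-L-r}-X_{t-L}|\le2\eta\sqrt{d+r}\qquad\text{for all }0\le r\le t-L.
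\]
Take $L:=t/(d\ln t)$, and condition on a path on $[0,t-L]$ with this property. The last stretch of the path then has its free law, reweighted by $e^{-\nu\Upsilon}$. Here $\Upsilon\ge0$ is the $\E^Y$-expected number of levels that $Y+X$ visits at a mark after time $t-L$ and at no earlier mark.

Put $O:=\osc_{[t-L,t]}(Y+X)$. Lemma \ref{l:avoid}, applied backwards from $t-L$, gives
\[
\Upsilon\le C\,\E^Y\big[(O+1)(O+\sqrt d)\big]/\sqrt t .
\]
Under the free law, the right side has mean at most $C\sqrt{Ld/t}\to0$. So the conditional law of the last stretch tends to the free law in total variation. A free increment over time $L$ lies in any given interval of length $2\sqrt L/\ln t$ with probability $o(1)$. Hence $|X_t|\ge\sqrt L/\ln t\ge t^{1/4}/\Lambda$ with probability tending to one.
\end{proof}

\section{Proof of Theorem \ref{thm:Z}}\label{s:Z}

Let $1\le M\le t^{1/100}$. Starting from the left end of $\mathcal B$, fit into $\mathcal B$ as many consecutive \emph{blocks} $J_i=[s_i,s_{i+1}]$, $1\le i\le n$, as possible, with $|J_i|=M\ell_{J_i}^2$. In this section and the next, $\ell_i:=\ell_{J_i}$. On each block $\ell$ varies by a factor $1+O(t^{-1/5})$. The part of $[0,t]$ not covered by blocks has $m$-measure $O(t^{-1/20})$ and $\tau$-measure $O(Tt^{-1/15})$. In particular $nM=T(1+O(t^{-1/15}))$. Put
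\[
x^i_r:=\frac{x_{s_i+r\ell_i^2}-x_{s_i}}{\ell_i}\quad(0\le r\le M),\qquad \mathcal U(x):=\sum_iU_M(x^i),\qquad \pi^\otimes:=z_M^{-n}e^{-\mathcal U}\,\mathbf P .
\]
Under $\pi^\otimes$ the paths $x^i$ are independent with law $\pi_M$.

\begin{proposition}\label{p:prod}
We have $e^{-CTM^{-1/4}}z_M^n\le\cZ\le z_M^n$ and $\mu\le e^{CTM^{-1/4}}\pi^\otimes$.
\end{proposition}

\begin{proof}
By Brownian scaling,
\[
U_M(x^i)=\ell_i^{-3}\int_{J_i}\E[g_{J_i}(x,R_{\cdot-s})]\dd s,\qquad\text{whereas}\qquad H(x)=\int_0^t\ell(s)^{-3}\,\E[g_{[0,t]}(x,D)\mid\sigma=s]\dd s .
\]
Since $\ell\le\ell_i$ on $J_i$, (M1) gives $H\ge\mathcal U$. This proves $\cZ\le z_M^n$, and it shows that the bound on $\mu$ follows from the lower bound on $\cZ$.

Let $w:=M^{1/8}t^{1/3}$ and suppose that $\sup|x|\le w$. Then $g_{[0,t]}(x,D)\le2w$. Given $\sigma=s\in J_i$, we have $g_{[0,t]}(x,D)=g_{J_i}(x,D)$ unless $D\le2w$ somewhere outside $J_i$. By (M3), the latter has probability at most $Cw\,{\rm dist}(s,J_i^c)^{-1/2}$. By (M2), the law of $D$ on $J_i$ has density at most $1+Ct^{-1/5}$ with respect to that of $R_{\cdot-s}$. Hence
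\[
H(x)\le\mathcal U(x)+Cwt^{-1/20}+Cw^2\sum_i\ell_i^{-3}|J_i|^{1/2}.
\]
The last sum is at most $M^{-1/2}\int_0^t\ell(s)^{-4}\dd s\le CM^{-1/2}t^{-1/3}$. So $H(x)\le\mathcal U(x)+CTM^{-1/4}$. By GCI,
\[
\mathbf E\big[e^{-\mathcal U};\,\sup|x|\le w\big]\ge z_M^n\,\mathbf P(\sup|x|\le w)\ge z_M^n\,e^{-CTM^{-1/4}},
\]
and the lower bound on $\cZ$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Z}]
Lemma \ref{l:dens} and Proposition \ref{p:prod} give $0\le-\ln z_M\le CM$, and then
\[
\big|T^{-1}\ln\cZ-M^{-1}\ln z_M\big|\le CM^{-1/4}\qquad(1\le M\le t^{1/100}).
\]
Using one large $t$ for two values of $M$, we see that $M^{-1}\ln z_M$ converges to a finite limit $-\mathfrak f$, with error $O(M^{-1/4})$. The choice $M=t^{1/100}$ gives $\ln\cZ=-\mathfrak fT+O(Tt^{-1/400})$. Since $U_1(x)>0$ for non-constant $x$, the bound $\cZ\le z_1^n$ for $M=1$ shows that $\mathfrak f\ge-\ln z_1>0$. Proposition \ref{p:comp}(i) completes the proof.
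\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s:main}

\subsection{Convergence of the increments}

Let $\mathcal F_d$ be the class of functionals $F$ on paths that are bounded by $1$, are $1$-Lipschitz for the supremum norm on $[-d,d]$, and are invariant under adding constants. Fix a Lipschitz function $\phi\ge0$ with compact support in $(0,1)$ and $\int\phi=1$. Constants may now depend on $\phi$. Put
\[
\Phi_F(x):=\frac1t\int_0^t\phi(s/t)\,F(x^{(s)})\dd s .
\]

\begin{lemma}\label{l:emp}
For $1\le d,M\le t^{1/100}$ and $F\in\mathcal F_d$,
\[
\mu\big(|\Phi_F-\E F(\zeta^M)|>CdM^{-1/8}\big)\le2\exp\{-t^{1/100}\}.
\]
\end{lemma}

\begin{proof}
We may assume $2d\le M$. Define
\[
\widetilde\Phi(x):=\sum_i\phi(s_i/t)\,\frac{|J_i|}{tM}\int_d^{M-d}F(x^i_{r+\cdot})\dd r .
\]
Its mean under $\pi^\otimes$ is $\E F(\zeta^M)+O(d/M+M/T)$. We have $|J_i|/(tM)\le C/T$, and $F(x^i_{r+\cdot})$ changes by at most $\int_{r-d}^{r+d}|(k^i)'|$ when $k$ is added to $x$. By Cauchy--Schwarz,
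\[
|\widetilde\Phi(x+k)-\widetilde\Phi(x)|\le Cd\,\|k\|/\sqrt T .
\]
Since $\mathcal U$ is convex, \eqref{PL} for $\pi^\otimes$ gives
\[
\pi^\otimes\big(|\widetilde\Phi-\pi^\otimes[\widetilde\Phi]|>r\big)\le Ce^{-cr^2T/d^2}.
\]
Take $r=C'dM^{-1/8}$ with $C'$ large. By Proposition \ref{p:prod}, the same event has $\mu$-probability at most $e^{-TM^{-1/4}}$.

It remains to compare $\widetilde\Phi$ with $\Phi_F$. By GCI, outside an event of $\mu$-probability $\exp\{-t^{1/100}\}$ we have $|x_r-x_{r'}|\le t^{1/100}(1+\sqrt{|r-r'|})$ for all $r,r'$. On a block, $\ell(s)/\ell_i=1+O(t^{-1/5})$. So replacing $\ell(s)$ by $\ell_i$ in $x^{(s)}$ changes its increments on $[-d,d]$ by at most $t^{-1/20}$. Hence $|\Phi_F-\widetilde\Phi|\le C(d/M+t^{-1/20})$.
\end{proof}

Applying the lemma with one large $t$ to $M$ and $M'\ge M$ gives $|\E F(\zeta^M)-\E F(\zeta^{M'})|\le CdM^{-1/8}$. By GCI, $\E|\zeta^M_r-\zeta^M_{r'}|^4\le3a^4|r-r'|^2$, so the family $(\zeta^M)$ is tight. Thus $\zeta^M$ converges in law to a continuous process $\zeta$. This process is symmetric, has stationary increments, and satisfies the same moment bound. Taking $M=t^{1/100}$, we obtain for $1\le d\le t^{1/100}$ and $F\in\mathcal F_d$,
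\begin{equation}\label{emp}
\mu\big(|\Phi_F-\E F(\zeta)|>Cd\,t^{-1/800}\big)\le2\exp\{-t^{1/100}\}.
\end{equation}

\subsection{Construction of $\Xi$}

Let $d$ be large and $d\le d'\le d^2$. Apply \eqref{emp} with $t=d^{2400}$ to
\[
F(x):=1\wedge\tfrac12\big|\langle x\rangle_d-\langle x\rangle_{d'}\big|,
\]
which belongs to $\mathcal F_{d^2}$. The error term in \eqref{emp} is $C/d$. By Proposition \ref{p:rig}(b), $\mu[\Phi_F]\le(\ln d)^Cd^{-1/10}$. Therefore $\E F(\zeta)\le d^{-1/11}$. These bounds are summable along $d,d^2,d^4,\dots$, so $\langle\zeta\rangle_d$ converges in probability as $d\to\infty$. Define
\[
\Xi:=\zeta-\lim_{d\to\infty}\langle\zeta\rangle_d .
\]
For fixed $s$, the moment bound gives $\E|\langle\zeta_{s+\cdot}\rangle_d-\langle\zeta\rangle_d|\le C|s|/\sqrt d$. So shifting time does not change the limit of the averages. Since $\zeta$ has stationary increments, $\Xi$ is stationary. It is symmetric, its law depends only on $a$ and $b$, and $\langle\Xi\rangle_d\to0$ in probability.

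\subsection{Proof of the scaling limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G$ be a measurable functional that is bounded by $1$ and is $1$-Lipschitz for the supremum norm on a fixed compact interval. Put $d:=t^{1/1600}$ and $F(x):=\frac12G(x-\langle x\rangle_d)$. Then $F\in\mathcal F_d$, and
\[
2\,\E F(\zeta)=\E G(\Xi-\langle\Xi\rangle_d)\to\E G(\Xi).
\]
By \eqref{emp} and Proposition \ref{p:comp}(ii), $2\Phi_F(W)\to\E G(\Xi)$ in $\widehat P$-probability. By Proposition \ref{p:rig}(b) with $\lambda=2\lambda_0$ and Proposition \ref{p:comp}(ii),(iii),
\[
\widehat P\big[\,|G(X^{(s)})-2F(W^{(s)})|\,\big]\to0,
\]
uniformly for $s/t$ in the support of $\phi$. Hence
\[
\frac1t\int_0^t\phi(s/t)\,G(X^{(s)})\dd s\ \longrightarrow\ \E G(\Xi)\qquad\text{in $P_t$-probability}.
\]
Approximating the normalised indicator of $[u,v]$ in $L^1$ by such functions $\phi$ gives the stated convergence.

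It remains to show that $\Xi_0$ has unbounded support. Suppose that $|\Xi_0|\le w$ almost surely. By stationarity and continuity, $\osc_\R\zeta\le2w$. Apply \eqref{emp} with $d=t^{1/1600}$, with $F(x):=1\wedge\frac12(\osc_{[-d,d]}x-2w)_+$, and with $\phi$ supported in $[\frac14,\frac34]$. Together with Lemma \ref{l:conf}, this yields $s=s(t)\in[t/4,3t/4]$ such that $\mu(E)\to1$, where
\[
E:=\big\{x\in\cC_{N(\ln t)}:\ \osc_{[-d,d]}x^{(s)}\le2w+1\big\}.
\]
Write $\ell=\ell(s)$. Let $f$ be the tent function supported on $I:=[s-\ell^2,s+\ell^2]$, with height $(4w+3)\ell$ at $s$. Then $E+f$ is disjoint from $E$.

For $x\in E$ we have $|x_r-x_s|\le(2w+1)\ell+\eta\sqrt{|r-s|}$ for all $r$. Apply \eqref{bar} on both sides of $I$. It shows that $B+x+f$ attains its maximum in $I$ with probability at most $C\,\E[(\ell+\osc_IB)^2]/t\le C/\ell$, where constants now depend on $w$. Since $f\ge0$, we also have $\max(B-x-f)\le\max(B-x)$. Hence $H(x+f)\le H(x)+C$ on $E$.

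The Cameron--Martin density of the shift by $f$ is bounded below on $E$, because $\|f\|\le C$ and $|\int f'\dd x|\le C$ there. So $\mu(E+f)\ge c\,\mu(E)$. This contradicts $\mu(E)\to1$.
\end{proof}

\end{document}
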